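\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2}
\newcommand{\Sph}{\mathbb S^1}
\newcommand{\LL}{\mathscr L}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title{Wavelength-scale statistics of magnetic eigenfunctions on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenfunctions of magnetic Schr\"odinger operators on a flat two-dimensional torus at the scale of their wavelength $\lambda^{-1}$. When the magnetic field has positive mean along every closed geodesic, we prove two predictions of Berry's random wave model, with no exceptional subsequence. First, the autocorrelation measured in a disc of radius $r\ge\lambda^{-1}$ is the Bessel function $J_0$, with mean square error $\cO((\lambda r)^{-1})$ as the centre varies. This is quantum unique ergodicity down to the Planck scale, and the rate is optimal. Second, the four-point functions obey Wick's rule in the limit, so that $\|u\|_{L^4}^4\to2$. The underlying estimates also hold for quasimodes and for non-abelian connections.
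\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Berry~\cite{Berry} predicted that an eigenfunction of a chaotic planar system, observed in a small region containing many wavelengths, resembles an isotropic Gaussian wave with covariance $J_0$. We ask whether there is an operator for which this can be proved, at the level of the second and fourth moments, for \emph{all} eigenfunctions. We show that there is an explicit open set of such operators, although their classical dynamics is integrable.

Let $\T=\R^2/\Gamma$ be a flat torus of area one, and let $\LL\to\T$ be a Hermitian line bundle with a smooth unitary connection $\nabla$. We set
\begin{equation}\label{e:def}
\Pi_j:=-i\nabla_j,\qquad H:=\Pi_1^2+\Pi_2^2,\qquad B:=-i[\Pi_1,\Pi_2].
\end{equation}
The real function $B$ is the \emph{magnetic field}. Every smooth function with integral in $2\pi\mathbb Z$ arises in this way. We assume that
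\begin{equation}\label{e:C0}
\int_\gamma B\,\dd s>0\qquad\text{for every closed geodesic }\gamma\text{ of }\T,
\end{equation}
which holds for instance if $B>0$. Given $V\in\mathcal C^\infty(\T,\R)$, we consider the solutions of
\begin{equation}\label{e:eigen}
(H+V)u=\lambda^2u,\qquad\|u\|_{L^2}=1,\qquad\lambda\ge2 .
\end{equation}
For $y\in\R^2$, let $(\tau_yu)(x)\in\LL_x$ be the parallel transport of $u(x+y)$ to $x$ along the straight segment. The profile of $u$ near $x$, in units of the wavelength, is
\[
U_x(y):=(\tau_{y/\lambda}u)(x).
\]
Its autocorrelation in the disc $D(x,r)\subset\R^2$ is the gauge invariant quantity
\[
\mathcal C_{x,r}(y):=\frac1{\pi r^2}\int_{D(x,r)}U_{x'}(y)\,\overline{U_{x'}(0)}\,\dd x'.
\]
In particular $\mathcal C_{x,r}(0)$ is the mean of $|u|^2$ on the disc.

\begin{theorem}[Equidistribution down to the wavelength]\label{t:berry}
Assume \eqref{e:C0} and let $Y>0$. There is $C>0$ such that every solution of \eqref{e:eigen} satisfies
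\begin{equation}\label{e:berry}
\int_{\T}\big|\mathcal C_{x,r}(y)-J_0(|y|)\big|^2\,\dd x\le\frac{C}{\lambda r}
\qquad\text{for all }|y|\le Y\text{ and }\lambda^{-1}\le r\le1 .
\end{equation}
In the same range, one has
\begin{equation}\label{e:berry-sup}
\sup_{x\in\T}\big|\mathcal C_{x,r}(y)-J_0(|y|)\big|\le C\lambda^{-1/2}r^{-3/2}\log\lambda .
\end{equation}
\end{theorem}

Recall that $J_0(|y|)$ is the Fourier transform of the uniform probability measure on the unit circle. Hence, as soon as $\lambda r\to\infty$, all but a vanishing proportion of the discs of radius $r$ carry the expected mass, and within them the momentum is uniformly distributed among the directions. By \eqref{e:berry-sup}, this holds in every disc when $r\ge\lambda^{-1/3+\varepsilon}$. The next result describes the fluctuations that remain at the scale $\lambda^{-1}$ itself.

\begin{theorem}[Gaussian fourth moments]\label{t:wick}
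Assume \eqref{e:C0}. Along every sequence of solutions of \eqref{e:eigen} with $\lambda\to\infty$, and for all $y_1,\dots,y_4\in\R^2$,
\begin{multline}\label{e:wick}
\int_{\T}U_x(y_1)\overline{U_x(y_2)}\,U_x(y_3)\overline{U_x(y_4)}\,\dd x\\
\longrightarrow J_0(|y_1-y_2|)J_0(|y_3-y_4|)+J_0(|y_1-y_4|)J_0(|y_3-y_2|).
\end{multline}
In particular, $\|u\|_{L^4}^4\to2$.
\end{theorem}

The limit in \eqref{e:wick} is the four-point function of the complex Gaussian wave. It also shows that \eqref{e:berry} cannot be improved, whatever the field and the sequence of eigenfunctions. Indeed, for fixed $R\ge1$, dominated convergence gives
\[
\int_{\T}\big|\mathcal C_{x,R/\lambda}(0)-1\big|^2\dd x\longrightarrow\frac1{(\pi R^2)^2}\iint_{|y|,|y'|<R}J_0(|y-y'|)^2\,\dd y\,\dd y'\asymp\frac1R .
\]
We do not treat moments of order larger than four, and we do not prove convergence in law to the Gaussian wave.

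\subsection{Quasimodes and bundles of higher rank}\label{ss:general}

Both theorems rest on an estimate that needs neither exact eigenfunctions nor an abelian field. Let $E\to\T$ be a Hermitian vector bundle of any rank with a smooth unitary connection, and define $\Pi$, $H$, $B$ and $\tau_y$ as above. The curvature $B$ is now a field of Hermitian endomorphisms. Condition \eqref{e:C0} is replaced by the existence of $T>0$ such that
\begin{equation}\label{e:C}
\frac1T\int_0^T\big(\tau_{s\omega}B\,\tau_{s\omega}^{-1}\big)(x)\,\dd s\quad\text{is positive definite for all }(x,\omega)\in\T\times\Sph .
\end{equation}
For line bundles, \eqref{e:C0} implies \eqref{e:C}; see Remark~\ref{r:C}. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2$, and $\Gamma^*$ for the set of $k\in\R^2$ such that $e^{ik\cdot x}$ is $\Gamma$-periodic. For a section $u$ in the domain of $H$, we put
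\[
N_\lambda(u):=\|u\|+\|(H-\lambda^2)u\|.
\]
A normalized eigenfunction of $H+V$ with eigenvalue $\lambda^2$ satisfies $N_\lambda(u)\le1+\|V\|_{L^\infty}$, for any bounded potential $V$.

\begin{theorem}\label{t:main}
Assume \eqref{e:C}. There is $C>0$ such that the following holds for all $\lambda\ge2$ and all $u,v$ in the domain of $H$.
\begin{enumerate}
\item[(i)] \textbf{Fourier coefficients.} For every $k\in\Gamma^*$ with $0<|k|\le\lambda$,
\[
\big|\langle e^{ik\cdot x}u,v\rangle\big|\le\frac{C}{\sqrt{\lambda|k|}}\,N_\lambda(u)N_\lambda(v).
\]
\item[(ii)] \textbf{Lebesgue norms.} One has
\[
\|u\|_{L^4}\le CN_\lambda(u),\qquad\|u\|_{L^\infty}\le C\lambda^{1/3}N_\lambda(u).
\]
\end{enumerate}
\end{theorem}

On a general closed surface, the corresponding bounds in (ii) are $\lambda^{1/8}$ and $\lambda^{1/2}$ \cite{Sogge88}.

\subsection{Relation to previous works}

\subsubsection*{Small-scale equidistribution and random waves}

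Quantum unique ergodicity, as conjectured in negative curvature by Rudnick and Sarnak~\cite{RS}, concerns observables that do not depend on the frequency. Its extension to all scales above the wavelength is suggested by Berry's model and by the experiments of Hejhal and Rackner~\cite{HejR}. In negative curvature, Han~\cite{Han} and Hezari--Rivi\`ere~\cite{HezR} reached logarithmic scales along subsequences of density one.

More is known for Hecke--Maass cusp forms if one assumes the generalized Lindel\"of hypothesis. Young~\cite{Young} then treats every disc of radius $\lambda^{-1/3+\varepsilon}$, Humphries~\cite{Hum} treats almost every disc of radius $\lambda^{-1+\varepsilon}$, and Buttcane--Khan~\cite{BK} obtain the Gaussian fourth moment. Humphries and Khan~\cite{HK} proved the last two statements unconditionally for the sparse subsequence of dihedral forms. Theorems~\ref{t:berry} and~\ref{t:wick} are unconditional counterparts of these three statements, for all eigenfunctions and without any arithmetic structure. To our knowledge, no operator on a closed surface was previously known to satisfy \eqref{e:berry} or \eqref{e:wick} along its whole spectrum.

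\subsubsection*{Flat tori without magnetic field}

For the Laplacian on $\T$, the uniform $L^4$ bound is due to Cooke~\cite{Cooke} and Zygmund~\cite{Zyg}. Their argument uses that the frequencies of an eigenfunction lie exactly on a circle. No such description is available here, because $\Pi_1$ and $\Pi_2$ do not commute. On the square torus, Lester--Rudnick~\cite{LR} and Granville--Wigman~\cite{GW} studied the distribution of mass near the Planck scale, and Bourgain~\cite{Bou} obtained the Gaussian limit for suitable eigenfunctions at generic energies. In that setting some selection is unavoidable, since plane waves violate both \eqref{e:berry} and \eqref{e:wick}.

\subsubsection*{Magnetic tori}

The closest work is that of Morin and Rivi\`ere~\cite{MR}. They discovered that a geometric condition on the averages of $B$, as in \eqref{e:C0}, forces quantum unique ergodicity on $\T$ for fixed observables. Conditions of this type appeared earlier in the control of Vlasov equations~\cite{GHK}. The mechanism behind their theorem is the slow rotation of the momentum by the field, and we use the same mechanism. In Section~\ref{s:momentum}, we pass from equidistribution in position to equidistribution in momentum by a quantitative version of an argument found in \cite{MR} and in \cite[Section~6]{Le}. The new points are an estimate that remains effective for frequencies $|k|$ as large as $\lambda$, and the computation of the fourth moment.

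\subsection{Strategy of the proof}

\noindent\textbf{Non-concentration of the momentum.}
Classically, the momentum runs along the circle of radius $\lambda$ at a speed of order $\lambda$. It therefore spends a fraction $\cO(\ell/\lambda)$ of the time in a transverse strip of width $\ell$. We prove the quantum version of this statement for every $\ell$ larger than a fixed constant. It takes the form of a bound on the resolvent of one component of $\Pi$, and follows from a positive commutator argument in the tradition of Putnam and Kato~\cite{Kato}.

\medskip
\noindent\textbf{Fourier coefficients.}
Multiplication by $e^{ik\cdot x}$ conserves the energy only along one line in momentum space. Outside a strip of width $\ell$ around that line, it is a commutator with $H$, up to an error of size $(|k|\ell)^{-1}$. The strip contributes $\ell/\lambda$. Taking $\ell$ of order $(\lambda/|k|)^{1/2}$ gives Theorem~\ref{t:main}(i). The $L^4$ bound and the variance bound then follow from Parseval's identity.

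\medskip
\noindent\textbf{The three pairings.}
Four unit vectors with $\xi_1+\xi_3=\xi_2+\xi_4$ can be paired in three ways. Two of the pairings are evaluated by Theorem~\ref{t:main}(i) and produce the two terms in \eqref{e:wick}. The third one, $\xi_1+\xi_3=0$, involves the slowly varying part of $u^2$. A compensated compactness argument, in the spirit of Murat and Tartar~\cite{Tartar}, reduces it to a weak limit. That limit vanishes because $\LL^{\otimes2}$ has no nonzero section that is parallel along an irrational direction.

\subsection{Structure of the paper}

Section~\ref{s:calculus} fixes the calculus. The resolvent estimate is proved in Section~\ref{s:resolvent}, and Theorem~\ref{t:main} is deduced from it in Section~\ref{s:densities}. Sections~\ref{s:momentum} and~\ref{s:fourth} are devoted to Theorems~\ref{t:berry} and~\ref{t:wick}.

\section{Connections and quantization}\label{s:calculus}

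From now on $h:=\lambda^{-1}$. For bounded $\lambda$, Theorems~\ref{t:berry} and~\ref{t:main} follow from elliptic regularity and the Sobolev embedding, so we always assume that $h$ is small. We write $y^\perp=(-y_2,y_1)$ and $\langle y\rangle=1+|y|$. The circle $\Sph$ carries its uniform probability measure.

\subsection{Parallel transport}

For a unit vector $\omega$, the unitary group $s\mapsto\tau_{s\omega}$ preserves smooth sections. Its generator $\omega\cdot\Pi$ is therefore essentially self-adjoint on them, and $\tau_y=e^{iy\cdot\Pi}$. Since $i[y\cdot\Pi,\Pi]=-y^\perp B$, we have
\begin{equation}\label{e:conj}
\tau_y\,\Pi\,\tau_y^{-1}=\Pi-y^\perp B^y,\qquad B^y:=\int_0^1\tau_{sy}B\,\tau_{sy}^{-1}\,\dd s .
\end{equation}
Here $B^y$ is a multiplication operator, and $B^y=B+\cO(|y|)$. By \eqref{e:conj} and induction, the norm of $\tau_y$ on each Sobolev space grows at most polynomially in $|y|$. We also have
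\begin{equation}\label{e:holonomy}
\tau_y\tau_{y'}=W_{y,y'}\,\tau_{y+y'},\qquad\sup_{\T}|W_{y,y'}-1|\le C|y||y'|,
\end{equation}
where $W_{y,y'}$ is the holonomy around the triangle with sides $y$ and $y'$.

Squaring \eqref{e:conj} gives
\begin{equation}\label{e:Htau}
[H,\tau_{hy}]u=2B\,(y^\perp\cdot h\Pi)\,\tau_{hy}u+\cO_{L^2}\big(h\langle y\rangle^CN_\lambda(u)\big),
\end{equation}
where we used that $\|h\Pi u\|\le CN_\lambda(u)$. In particular,
\begin{equation}\label{e:Ntau}
N_\lambda(\tau_{hy}u)\le C\langle y\rangle^CN_\lambda(u).
\end{equation}

\begin{remark}\label{r:C}
Suppose that \eqref{e:C} fails for a line bundle and for every $T$. A weak limit of uniform measures on longer and longer segments is then a probability measure on $\T\times\Sph$, invariant under the geodesic flow, for which the integral of $B$ is nonpositive. The same is true of one of its ergodic components. Such a component projects either to a closed geodesic or to the Lebesgue measure, which is itself an average of closed geodesics. This contradicts \eqref{e:C0}. Note also that \eqref{e:C0} gives $\int_{\T}B>0$.
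\end{remark}

\subsection{Semiclassical calculus}

Let $E,E'$ be two bundles with unitary connections and Laplacians $H,H'$. Let $a(x,\xi)$ be a smooth symbol with values in $\operatorname{Hom}(E_x,E'_x)$, compactly supported in $\xi\in\R^2$. We write $a(x,\xi)=\int\check a(x,y)e^{iy\cdot\xi}\dd y$ and set
\[
\Op(a):=\int_{\R^2}\check a(x,y)\,\tau_{hy}\,\dd y .
\]
A symbol independent of $\xi$ is quantized as a multiplication operator, and we allow sums of symbols of these two kinds. In a local trivialization, $\Op(a)$ is an ordinary semiclassical pseudodifferential operator with principal symbol $a$. We use the following standard facts \cite[Chapters 4, 8 and 14]{Zw}. The remainders in (a) and (b) are in operator norm on $L^2$. For symbols supported in a fixed compact set, they are controlled by finitely many derivatives.
\begin{enumerate}
\item[(a)] $\Op(a)$ is bounded uniformly in $h$. One has $\Op(a)^*=\Op(a^*)+\cO(h)$ and $\Op(a)\Op(b)=\Op(ab)+\cO(h)$. If $a$ is Hermitian and $a\ge c>0$, then $\operatorname{Re}\langle\Op(a)z,z\rangle\ge\frac c2\|z\|^2$ for small $h$.
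\item[(b)] If $a$ is compactly supported, then $h\Pi_j\Op(a)=\Op(\xi_ja)+\cO(h)$ and
\begin{equation}\label{e:commutator}
\frac{ih}2\big(H'\Op(a)-\Op(a)H\big)=\Op(\xi\cdot\nabla a)+\cO(h),
\end{equation}
where $\nabla$ is the induced covariant derivative in the variable $x$.
\item[(c)] If $a$ vanishes for $|\xi|=1$, then $\|\Op(a)z\|\le C\big(h\|z\|+h^2\|(H-\lambda^2)z\|\big)$.
\item[(d)] Let $a$ be supported in $\T\times K$ with $K$ compact, and let $\psi$ be a cutoff supported in a trivializing chart. The Fourier transform of $\psi\Op(a)z$ at $\zeta$ is $\cO((\lambda+|\zeta|)^{-\infty})\|z\|$ when $h\zeta$ stays at a fixed positive distance from $K$.
\end{enumerate}
For \eqref{e:commutator}, note that if $\nabla=\dd-iA$ locally, then $h^2H$ has symbol $|\xi|^2-2h\,\xi\cdot A+\cO(h^2)$. Property (c) is obtained by dividing $a$ by $|\xi|^2-1$.

\begin{lemma}\label{l:multipliers}
Let $a=a(\xi)$ be a scalar symbol. Then $N_\lambda(\Op(a)u)\le CN_\lambda(u)$ and
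\begin{equation}\label{e:rotation}
i[H,\Op(a)]u=-2B\Op(\partial_\theta a)u+\cO_{L^2}\big(hN_\lambda(u)\big),\qquad\partial_\theta:=\xi^\perp\cdot\partial_\xi .
\end{equation}
If moreover $a$ vanishes on $\Sph$, then $\|\Op(a)u\|_{L^4}\le Ch^{1/2}N_\lambda(u)$.
\end{lemma}

\begin{proof}
For the first two claims we may assume that $a$ is compactly supported. Since $\nabla a=0$, the commutator $[H,\Op(a)]$ is bounded by \eqref{e:commutator}, which gives the first claim. Duhamel's formula and \eqref{e:conj} give $\partial_{y_j}\tau_{hy}=ih\Pi_j\tau_{hy}+\cO(h^2|y|)$. Hence \eqref{e:Htau} yields
\[
i[H,\Op(a)]u=2B\int\check a(y)\,(y^\perp\cdot\partial_y)\tau_{hy}u\,\dd y+\cO_{L^2}(hN_\lambda(u)),
\]
and an integration by parts proves \eqref{e:rotation}. Finally, if $\|w\|\le h$ and $N_\lambda(w)\le1$, then $\langle Hw,w\rangle\le2$. The inequality $\|w\|_{L^4}^2\le C\|w\|(\|w\|+\|\Pi w\|)$ therefore shows that
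\begin{equation}\label{e:smallL4}
\|w\|\le h\ \text{ and }\ N_\lambda(w)\le1\quad\Longrightarrow\quad\|w\|_{L^4}\le Ch^{1/2}.
\end{equation}
By (c), this applies to a multiple of $\Op(a)u$ when $a$ vanishes on $\Sph$.
\end{proof}

\subsection{Positivity of the curvature on quasimodes}

Condition \eqref{e:C} enters the proof of Theorem~\ref{t:main} only through the next lemma. Its proof is the usual averaging argument of geometric control~\cite{BLR}. The lemma is trivial when $B>0$.

\begin{lemma}\label{l:control}
Assume \eqref{e:C}. There are $c,C>0$ such that, for small $h$ and every smooth section $z$,
\[
c\|z\|^2\le\langle Bz,z\rangle+Ch^2\|(H-\lambda^2)z\|^2 .
\]
\end{lemma}

\begin{proof}
For $\omega\in\Sph$, set $g(\cdot,\omega):=\frac1T\int_0^T(T-s)\,\tau_{s\omega}B\tau_{s\omega}^{-1}\,\dd s$, and extend $g$ to a compactly supported Hermitian symbol. An integration by parts in $s$ shows that, for $|\xi|=1$, the symbol $B+\xi\cdot\nabla g$ equals the average in \eqref{e:C}. It is therefore at least $c_1>0$ for $\xi$ in a neighborhood of $\Sph$. Let $0\le\chi(\xi)\le1$ be a cutoff supported in this neighborhood and equal to $1$ on $\Sph$. For a large constant $K$, we have $B+\xi\cdot\nabla g+K(1-\chi)\ge c_1$ everywhere. We apply (a) to this symbol, and we estimate its last two terms by \eqref{e:commutator} and (c). This gives
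\[
\tfrac{c_1}2\|z\|^2\le\langle Bz,z\rangle+Ch\|(H-\lambda^2)z\|\,\|z\|+Ch\|z\|^2,
\]
and the lemma follows.
\end{proof}

\section{A resolvent estimate for the momentum}\label{s:resolvent}

In this section and the next one, $E$ has any rank and satisfies \eqref{e:C}. Fix $\omega\in\Sph$ and $p\in\R$, and set
\[
P:=\omega\cdot\Pi,\qquad Q:=\omega^\perp\cdot\Pi,\qquad X:=P-p,\qquad R_t:=(X+it)^{-1}\quad(t\in\R,\ |t|\ge1).
\]
Then $H=P^2+Q^2$ and $[P,Q]=iB$. We have $R_t^*=R_{-t}$, $\|R_t\|\le|t|^{-1}$ and $\|R_tw\|=\|R_{-t}w\|$. Since $R_t$ is a Laplace transform of the group $e^{-isp}\tau_{s\omega}$, its norm on each Sobolev space is $\cO(|t|^{-1})$. In particular it preserves smooth sections, on which all the computations below take place. Writing $B':=\nabla_\omega B$, we have
\begin{equation}\label{e:res-comm}
[Q,R_t]=iR_tBR_t,\qquad[B,R_t]=-iR_tB'R_t,\qquad[H,R_t]=iR_t(QB+BQ)R_t .
\end{equation}

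We say that $u$ is \emph{admissible} if $N_\lambda(u)\le1$ and $u$ lies in the range of $\mathbf 1_{[0,2\lambda^2]}(H)$. In that case $u$ and $f:=(H-\lambda^2)u$ are smooth, and
\begin{equation}\label{e:admissible}
\|Pu\|+\|Qu\|+\|Qf\|\le C\lambda .
\end{equation}

\begin{proposition}\label{p:resolvent}
There are $\ell_0\ge1$ and $C>0$ such that, for all admissible $u$, all $\omega\in\Sph$, all $|p|\le\lambda/2$ and all $\ell_0\le\ell\le\lambda$,
\[
\|R_{\pm\ell}u\|\le C(\lambda\ell)^{-1/2},\qquad\|QR_{\pm\ell}u\|\le C(\lambda/\ell)^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $w:=Qu$ and
\[
S:=\sup_{t\ge\ell_0}\,t\,\|R_tw\|^2 .
\]
This quantity is finite, since it is at most $\|w\|^2$. In the first three steps we prove that $S\le C\lambda$. There $\ell\ge\ell_0$ is arbitrary, and the constants do not depend on $\ell_0\ge1$.

\medskip\noindent\textbf{1. A virial identity.}
Consider the bounded operator
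\[
\Theta:=\arctan(X/\ell)=\frac12\int_\ell^\infty(R_t+R_{-t})\,\dd t .
\]
On smooth sections the integral converges in every Sobolev space, because $R_t+R_{-t}=2R_tR_{-t}X$. By \eqref{e:res-comm},
\[
\mathcal B:=i[Q,\Theta]=-\frac12\int_{|t|\ge\ell}R_tBR_t\,\dd t,\qquad\big\|[Q,\mathcal B]\big\|\le C .
\]
Since $\Theta$ commutes with $P$, we have
\[
i[H,\Theta Q]=(Q\mathcal B+\mathcal BQ)Q-\Theta(PB+BP)=2Q\mathcal BQ-[Q,\mathcal B]Q-\Theta(PB+BP).
\]
We take the expectation in the state $u$. The left-hand side gives $i\langle\Theta Qu,f\rangle-i\langle\Theta Qf,u\rangle$, which is $\cO(\lambda)$ by \eqref{e:admissible}. The last two terms on the right are also $\cO(\lambda)$. Hence
\begin{equation}\label{e:virial}
|\langle\mathcal Bw,w\rangle|\le C\lambda .
\end{equation}

\medskip\noindent\textbf{2. The leading part of $\mathcal B$.}
By \eqref{e:res-comm}, $R_tBR_t=BR_t^2+iR_tB'R_t^2$. Moreover $R_t^2=i\partial_tR_t$, so that $-\frac12\int_{|t|\ge\ell}R_t^2\,\dd t=\ell R_{-\ell}R_\ell$. Commuting $B$ with $R_{-\ell}$, we obtain
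\[
\mathcal B=\ell R_{-\ell}BR_\ell-i\ell R_{-\ell}B'R_{-\ell}R_\ell-\frac i2\int_{|t|\ge\ell}R_tB'R_t^2\,\dd t .
\]
The expectations of the last two terms in the state $w$ are bounded by
\[
C\|R_\ell w\|^2+C\int_\ell^\infty\|R_tw\|^2\,\frac{\dd t}t\le\frac{CS}\ell .
\]
With $z:=R_\ell w$, the estimate \eqref{e:virial} therefore gives
\begin{equation}\label{e:Bz}
\ell\,\langle Bz,z\rangle\le C\lambda+CS/\ell .
\end{equation}

\medskip\noindent\textbf{3. Positivity.}
We have $(H-\lambda^2)w=Qf+i(PB+BP)u$, whose norm is $\cO(\lambda)$. The last identity in \eqref{e:res-comm} then yields
\[
\|(H-\lambda^2)z\|\le C\ell^{-1}\big(\lambda+\|Qz\|+\|z\|\big).
\]
From $\|Qz\|^2\le\langle Hz,z\rangle$ we get $\|Qz\|\le\lambda\|z\|+h\|(H-\lambda^2)z\|$. For small $h$, it follows that
\[
h\|(H-\lambda^2)z\|\le C\ell^{-1}(1+\|z\|).
\]
We insert this bound and \eqref{e:Bz} into Lemma~\ref{l:control}, and find
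\[
\ell\|z\|^2\le C\lambda+\frac{CS}\ell+\frac C\ell\,(1+\|z\|^2)\le C\lambda+\frac{CS}{\ell_0}.
\]
Taking the supremum over $\ell\ge\ell_0$ gives $S\le C\lambda+CS/\ell_0$. We now fix $\ell_0$ large enough, and obtain $S\le C\lambda$. Since $QR_tu=R_tw+iR_tBR_tu$, this proves the second estimate of the proposition.

\medskip\noindent\textbf{4. Removing the factor $Q$.}
The equation reads $(\lambda^2-P^2)u=Qw-f$. Applying $R_\ell$ and pairing with $R_\ell u$, we get
\[
\langle(\lambda^2-P^2)R_\ell u,R_\ell u\rangle=\langle R_\ell w,QR_\ell u\rangle-i\langle R_\ell BR_\ell w,R_\ell u\rangle-\langle R_\ell f,R_\ell u\rangle=\cO(\lambda/\ell).
\]
As $|p|\le\lambda/2$, we have $P^2\le2X^2+\lambda^2/2$. Also $\|XR_\ell u\|\le1$. The left-hand side is thus at least $\frac{\lambda^2}2\|R_\ell u\|^2-2$, and the first estimate follows because $\ell\le\lambda$.
\end{proof}

\section{Regularity of the densities}\label{s:densities}

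\subsection{Fourier coefficients}

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
Assume that $N_\lambda(u),N_\lambda(v)\le1$. The components of $u$ and $v$ in the range of $\mathbf 1_{(2\lambda^2,\infty)}(H)$ have norm at most $\lambda^{-2}$. We may discard them and suppose that $u$ and $v$ are admissible.

Write $k=\kappa\omega$ with $\kappa=|k|$, and let $e_k$ denote multiplication by $e^{ik\cdot x}$. We use the notation of Section~\ref{s:resolvent} with $p=-\kappa/2$, and we denote by $R'_t$ the resolvents corresponding to $p=\kappa/2$. The operator $e_k$ commutes with $Q$ and satisfies $Pe_k=e_k(P+\kappa)$. Consequently
\[
e_kR_t=R'_te_k,\qquad[H,e_k]=2\kappa\,e_kX .
\]
Let $G:=\frac12(R_\ell+R_{-\ell})=X(X^2+\ell^2)^{-1}$. Then $1=XG+\ell^2R_{-\ell}R_\ell$ and $[H,e_kG]=2\kappa\,e_kXG+e_k[H,G]$. Together with \eqref{e:res-comm}, this gives the exact decomposition
\begin{equation}\label{e:decomposition}
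e_k=\ell^2R'_{-\ell}\,e_kR_\ell+\frac1{2\kappa}[H,e_kG]-\frac i{4\kappa}\sum_\pm R'_{\pm\ell}\,e_k(QB+BQ)R_{\pm\ell}.
\end{equation}
We choose $\ell:=\ell_0(\lambda/\kappa)^{1/2}$. Since $\kappa$ is at most $\lambda$ and is bounded below on $\Gamma^*\setminus\{0\}$, we have $\ell_0\le\ell\le\lambda$ for large $\lambda$. We apply \eqref{e:decomposition} to $u$, pair with $v$, and use Proposition~\ref{p:resolvent}. The first term is at most
\[
\ell^2\|R_\ell u\|\,\|R'_\ell v\|\le C\ell/\lambda .
\]
The second term is at most $\kappa^{-1}\|G\|\le(\kappa\ell)^{-1}$. The third term is at most
\[
\frac C\kappa\sum_\pm\big(\|QR_{\pm\ell}u\|+\|R_{\pm\ell}u\|\big)\,\|R'_{\mp\ell}v\|\le\frac C{\kappa\ell}.
\]
With our choice of $\ell$, each of the three bounds is $\cO((\lambda\kappa)^{-1/2})$.
\end{proof}

\subsection{Lebesgue norms and averages over discs}

\begin{proof}[Proof of the $L^4$ bound in Theorem~\ref{t:main}(ii)]
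Assume that $N_\lambda(u)\le1$. Choose finitely many $\chi_j\in\mathcal C_c^\infty(\R^2)$, with supports of diameter at most $1/2$, whose sum equals $1$ on $\Sph$. Set $u_j:=\Op(\chi_j)u$. By Lemma~\ref{l:multipliers}, $N_\lambda(u_j)\le C$ and $u-\sum_ju_j$ is $\cO(h^{1/2})$ in $L^4$. By property (d), the Fourier coefficients of $|u_j|^2$ are $\cO(|k|^{-\infty})$ for $|k|>\lambda$. Parseval's identity and Theorem~\ref{t:main}(i) give
\[
\|u_j\|_{L^4}^4\le C+C\sum_{0<|k|\le\lambda}\frac1{\lambda|k|}\le C .\qedhere
\]
\end{proof}

\begin{corollary}\label{c:discs}
Let $N_\lambda(u),N_\lambda(v)\le1$ and $\lambda^{-1}\le r\le1$. Let $\rho(x)$ be the inner product of $u(x)$ and $v(x)$ in $E_x$, and let $\rho_r(x)$ be the mean of $\rho$ on $D(x,r)$. Then
\[
\int_{\T}\big|\rho_r-\langle u,v\rangle\big|^2\dd x\le\frac C{\lambda r},\qquad\sup_{\T}\big|\rho_r-\langle u,v\rangle\big|\le C\lambda^{-1/2}r^{-3/2}\log\lambda .
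\]
If the mean is taken with a fixed smooth compactly supported weight rescaled to size $r$, the logarithm can be omitted.
\end{corollary}

\begin{proof}
Averaging multiplies $\widehat\rho(k)$ by $m(rk)$, where $m(0)=1$ and $|m(\zeta)|\le C\langle\zeta\rangle^{-3/2}$. We use Theorem~\ref{t:main}(i) for $0<|k|\le\lambda$. For $|k|>\lambda$, we use $\|\rho\|_{L^2}\le\|u\|_{L^4}\|v\|_{L^4}\le C$. The integral is then bounded by
\[
C\sum_{0<|k|\le\lambda}\frac{\langle rk\rangle^{-3}}{\lambda|k|}+\frac C{(\lambda r)^3}\le\frac C{\lambda r}.
\]
The supremum is bounded by
\[
C\sum_{0<|k|\le\lambda}\frac{|m(rk)|}{\sqrt{\lambda|k|}}+C\Big(\sum_{|k|>\lambda}|rk|^{-3}\Big)^{1/2}\le C\lambda^{-1/2}r^{-3/2}\log\lambda .
\]
For a smooth weight, $m$ decays rapidly and the first sum produces no logarithm.
\end{proof}

\begin{proof}[Proof of the $L^\infty$ bound in Theorem~\ref{t:main}(ii)]
We pass from the mass of small discs to a pointwise bound, as in \cite{Sogge16}. Let $N_\lambda(u)\le1$ and $r:=\lambda^{-1/3}$. We take an arbitrary point of $\T$ as the origin and set $D:=D(0,r)$. Corollary~\ref{c:discs}, with a smooth weight, gives $\|u\|_{L^2(D)}\le Cr$. In a trivialization taken from a fixed finite atlas, $H+\Delta$ has order one, so $\|(\Delta+\lambda^2)u\|_{L^2(D)}\le C\lambda$.

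Let $K(x):=\frac i4H_0^{(1)}(\lambda|x|)$ be the outgoing fundamental solution of $-\Delta-\lambda^2$. It satisfies $|K(x)|\le C|\lambda x|^{-1/2}$, and $|\nabla K(x)|\le C\lambda|\lambda x|^{-1/2}$ for $|\lambda x|\ge1$. Let $\psi$ be a cutoff at scale $r$, supported in $D$ and equal to $1$ on $D(0,r/2)$. Then
\[
u(0)=-\int\psi K\,(\Delta+\lambda^2)u\,\dd x+\int u\,[\Delta,\psi]K\,\dd x .
\]
We have $\|\psi K\|\le C(r/\lambda)^{1/2}$ and $\|[\Delta,\psi]K\|\le C(\lambda/r)^{1/2}$. Both terms are therefore $\cO((\lambda r)^{1/2})=\cO(\lambda^{1/3})$.
\end{proof}

\section{Distribution of the momentum}\label{s:momentum}

For the rest of the paper, $E=\LL$ is a line bundle satisfying \eqref{e:C0}, and $u$ solves \eqref{e:eigen}. We need the equidistribution theorem of \cite{MR} with a rate.

\begin{lemma}\label{l:que}
For every scalar symbol $a(x,\xi)$,
\[
\langle\Op(a)u,u\rangle=\int_{\T\times\Sph}a+\cO(h^{1/2}).
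\]
\end{lemma}

\begin{proof}
Expand $a=\sum_ke^{ik\cdot x}a_k(\xi)$, so that $\Op(a)=\sum_ke^{ik\cdot x}\Op(a_k)$. The seminorms of $a_k$ decay rapidly in $k$. We bound the terms with $0<|k|\le\lambda$ by Theorem~\ref{t:main}(i) and Lemma~\ref{l:multipliers}, and the terms with $|k|>\lambda$ trivially. This gives
\begin{equation}\label{e:x-average}
\langle\Op(a)u,u\rangle=\langle\Op(a_0)u,u\rangle+\cO(h^{1/2}).
\end{equation}
Choose $b\in\mathcal C_c^\infty(\R^2)$ such that $\partial_\theta b=a_0-\int_{\Sph}a_0$ on $\Sph$. By property (c), it remains to show that $\langle\Op(\partial_\theta b)u,u\rangle=\cO(h^{1/2})$. We have $\langle[H+V,\Op(b)]u,u\rangle=0$ and $[V,\Op(b)]=\cO(h)$. Hence \eqref{e:rotation} gives $\langle B\Op(\partial_\theta b)u,u\rangle=\cO(h)$. Applying \eqref{e:x-average} to the symbol $B\,\partial_\theta b$, we obtain
\[
\Big(\int_{\T}B\Big)\,\langle\Op(\partial_\theta b)u,u\rangle=\cO(h^{1/2}).
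\]
The first factor is positive, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:berry}]
Let $\chi\in\mathcal C_c^\infty(\R^2)$ be equal to $1$ on $\Sph$. By property (c) and \eqref{e:holonomy}, uniformly for $|y|\le Y$,
\begin{equation}\label{e:tau-op}
\tau_{hy}u=\Op(e^{iy\cdot\xi}\chi)u+\cO_{L^2}(h).
\end{equation}
Lemma~\ref{l:que} then gives $\langle\tau_{hy}u,u\rangle=J_0(|y|)+\cO(h^{1/2})$. By \eqref{e:Ntau}, we may apply Corollary~\ref{c:discs} to the pair $(\tau_{hy}u,u)$, for which $\rho_r(x)=\mathcal C_{x,r}(y)$. Both \eqref{e:berry} and \eqref{e:berry-sup} follow.
\end{proof}

\section{The fourth moment}\label{s:fourth}

We fix a sequence of solutions of \eqref{e:eigen} with $h\to0$. Given $a_1,\dots,a_4\in\mathcal C_c^\infty(\R^2)$, we write $u_j:=\Op(a_j)u$. These sections are bounded in $L^4$, by Lemma~\ref{l:multipliers} and Theorem~\ref{t:main}. Our goal is to prove that
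\begin{equation}\label{e:goal}
\int_{\T}u_1\overline{u_2}\,u_3\overline{u_4}\,\dd x\longrightarrow\int_{\Sph}a_1\overline{a_2}\int_{\Sph}a_3\overline{a_4}+\int_{\Sph}a_1\overline{a_4}\int_{\Sph}a_3\overline{a_2}.
\end{equation}

\subsection{Opposite momenta do not correlate}

The first lemma is a version of the classical fact that a smooth cocycle of nonzero degree is not a measurable coboundary~\cite{Fur}.

\begin{lemma}\label{l:dense}
The sections $\omega\cdot\nabla g(x,\omega)$, with $g\in\mathcal C^\infty(\T\times\Sph,\LL^{\otimes2})$, are dense in $L^2(\T\times\Sph,\LL^{\otimes2})$.
\end{lemma}

\begin{proof}
Let $\sigma$ be orthogonal to all of them. For almost every $\omega$, the section $s:=\sigma(\cdot,\omega)$ lies in the kernel of the self-adjoint operator $P=\omega\cdot\Pi$, and the linear flow in the direction $\omega$ is ergodic on $\T$. Thus $|s|$ is constant. The curvature of $\LL^{\otimes2}$ is $2B$, so \eqref{e:conj} gives
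\[
0=\langle\tau_yPs,s\rangle=\langle P\tau_ys,s\rangle-2(\omega\cdot y^\perp)\langle B^y\tau_ys,s\rangle=-2(\omega\cdot y^\perp)\langle B^y\tau_ys,s\rangle .
\]
Taking $y=t\omega^\perp$, dividing by $t$ and letting $t\to0$, we find $|s|^2\int_{\T}B=0$. Hence $s=0$.
\end{proof}

\begin{proposition}\label{p:opposite}
Let $\eta,\zeta\in\Sph$ with $\eta\ne\pm\zeta$. There is $\delta>0$ with the following property. If $a_1,a_2,a_3,a_4$ are supported within distance $\delta$ of $\eta,\zeta,-\eta,-\zeta$ respectively, then the integral in \eqref{e:goal} tends to $0$.
\end{proposition}

\begin{proof}
For a unit vector $\omega$, let $\mathcal K_\omega:=\{k\in\Gamma^*:|k\cdot\omega|\ge\gamma|k|\}$. We fix $\gamma>0$ so small that $\Gamma^*=\mathcal K_\eta\cup\mathcal K_\zeta$, and we take $\delta:=\gamma/4$. Choose finitely many smooth sections $\Phi$ of $\LL^{\otimes2}$ with $\sum|\Phi|^2=1$. By Parseval's identity, the integral in \eqref{e:goal} is the sum over these sections of
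\begin{equation}\label{e:cc}
\sum_{k\in\Gamma^*}c(k)\overline{c'(k)},
\end{equation}
where $c$ and $c'$ are the Fourier coefficients of the scalar functions $u_1u_3\overline\Phi$ and $u_2u_4\overline\Phi$. Both sequences are bounded in $\ell^2$. We study $c(k)$ in three ranges of frequencies.

The conjugate $\overline u$ is a section of $\LL^{-1}$, and $N_\lambda(\overline u)\le C$ for the conjugate connection. For a compactly supported symbol $a$ with values in $\operatorname{Hom}(\LL^{-1},\LL)=\LL^{\otimes2}$, set
\[
I(k,a):=\langle e^{ik\cdot x}\Op(a)\overline u,u_1\rangle .
\]
Then $\overline{c(k)}=I(k,a_*)$, where $a_*(x,\xi):=\Phi(x)\overline{a_3(-\xi)}$ is supported in $|\xi-\eta|\le\delta$. Let $g$ be a symbol of the same type. Since $N_\lambda(\overline u)$ and $N_\lambda(u_1)$ are bounded,
\[
\big\langle\big(H_{\LL}\,e^{ik\cdot x}\Op(g)-e^{ik\cdot x}\Op(g)H_{\LL^{-1}}\big)\overline u,u_1\big\rangle=\cO(1).
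\]
We multiply this by $ih/2$, and use $H_{\LL}e^{ik\cdot x}=e^{ik\cdot x}(H_{\LL}+2k\cdot\Pi+|k|^2)$ together with property (b). With $m_k(\xi):=ik\cdot(\xi+hk/2)$, we obtain
\begin{equation}\label{e:transport}
I(k,\,m_kg+\xi\cdot\nabla g)=\cO(h\langle k\rangle),
\end{equation}
where the implied constant is bounded by a seminorm of $g$.

\medskip\noindent\textbf{1. Bounded frequencies.}
By \eqref{e:transport}, $I(0,\xi\cdot\nabla g)\to0$ for every $g$. By property (a) and the complex conjugate of Lemma~\ref{l:que},
\[
\limsup|I(0,a)|^2\le C\limsup\|\Op(a)\overline u\|^2=C\int_{\T\times\Sph}|a|^2 .
\]
Lemma~\ref{l:dense} now shows that $I(0,a)\to0$ for every $a$. Taking $a=e^{ik\cdot x}a_*$, we see that $c(k)\to0$ for each fixed $k$.

\medskip\noindent\textbf{2. Intermediate frequencies.}
Let $k\in\mathcal K_\eta$ with $0<|k|\le\gamma\lambda/2$. On the support of $a_*$ we have $|m_k|\ge\gamma|k|/2$. The symbol
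\[
g:=\frac{a_*}{m_k}-\frac{\xi\cdot\nabla a_*}{m_k^2}
\]
is therefore $\cO(|k|^{-1})$ with all its derivatives, and $m_kg+\xi\cdot\nabla g=a_*-m_k^{-2}(\xi\cdot\nabla)^2a_*$. Hence \eqref{e:transport} gives
\[
|c(k)|\le C(|k|^{-2}+h).
\]

\medskip\noindent\textbf{3. Frequencies of order $\lambda$.}
Fix $0<\varepsilon<\gamma/2$. We claim that $\sum|c(k)|^2\to0$ when the sum runs over $k\in\mathcal K_\eta$ with $|k|\ge\varepsilon\lambda$. By Lemma~\ref{l:multipliers}, we may assume that $a_1$ and $a_3$ are supported within distance $\varepsilon'\le\delta$ of $\Sph$, since this changes $u_1u_3$ by $o(1)$ in $L^2$. By property (d), $c(k)$ is then $\cO((\lambda+|k|)^{-\infty})$ unless $hk$ lies within distance $3\varepsilon'$ of a chord $\xi-\xi'$, where $\xi,\xi'\in\Sph$ are within distance $2\delta$ of $\eta$. Such a chord is orthogonal to $\xi+\xi'$, so that
\[
|(\xi-\xi')\cdot\eta|\le2\delta|\xi-\xi'|=\tfrac\gamma2|\xi-\xi'| .
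\]
For $\varepsilon'$ small in terms of $\varepsilon$ and $\gamma$, this excludes all the frequencies under consideration. The claim follows.

\medskip
Steps 2 and 3 give, for every $K\ge1$,
\[
\limsup\sum_{k\in\mathcal K_\eta,\ |k|>K}|c(k)|^2\le C(K^{-2}+\varepsilon^2).
\]
The same bound holds for $c'$ on $\mathcal K_\zeta$. By Step 1 and the Cauchy--Schwarz inequality, the upper limit of the modulus of \eqref{e:cc} is at most $C(K^{-1}+\varepsilon)$. We let $K\to\infty$ and $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:wick}}

Let $M_h(y_1,\dots,y_4)$ be the integral on the left of \eqref{e:wick}. It is bounded by $\|u\|_{L^4}^4\le C$ on all of $\R^8$. For a Schwartz function
\[
A(\xi_1,\dots,\xi_4)=\int_{\R^8}\widetilde A(y)\,e^{i(y_1\cdot\xi_1-y_2\cdot\xi_2+y_3\cdot\xi_3-y_4\cdot\xi_4)}\,\dd y,
\]
we set $\cM_h(A):=\int\widetilde A\,M_h\,\dd y$. When $A=a_1\otimes\overline{a_2}\otimes a_3\otimes\overline{a_4}$, this is the integral in \eqref{e:goal}. The tempered distributions $\cM_h$ form a bounded family. Let $\cM$ be one of their limit points, and let
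\[
Z_1:=\{(\eta,\eta,\zeta,\zeta)\},\qquad Z_2:=\{(\eta,\zeta,\zeta,\eta)\},\qquad Z_3:=\{(\eta,\zeta,-\eta,-\zeta)\},
\]
where $\eta$ and $\zeta$ run over $\Sph$. Each $Z_j$ carries the probability measure of $\Sph\times\Sph$. To prove \eqref{e:goal}, it suffices to show that
\begin{equation}\label{e:M}
\cM(A)=\int_{Z_1}A+\int_{Z_2}A\qquad\text{for every }A\in\mathcal C_c^\infty(\R^8).
\end{equation}
By expansion in Fourier series, every such $A$ is a sum of tensor products, supported in a fixed cube, whose seminorms decay rapidly.

\medskip\noindent\textbf{1. The support of $\cM$.}
By Lemma~\ref{l:multipliers}, the integral in \eqref{e:goal} tends to $0$ if one of the $a_j$ vanishes on $\Sph$. By property (d), it also tends to $0$ if $\xi_1-\xi_2+\xi_3-\xi_4$ does not vanish on the product of the supports. Hence $\cM$ is supported on the quadruples of unit vectors with $\xi_1+\xi_3=\xi_2+\xi_4$. A nonzero vector is a sum of two unit vectors in at most one way, up to order. This set is therefore $Z_1\cup Z_2\cup Z_3$. By Proposition~\ref{p:opposite},
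\begin{equation}\label{e:support}
\operatorname{supp}\cM\subset Z_1\cup Z_2 .
\end{equation}

\medskip\noindent\textbf{2. The contributions of $Z_1$ and $Z_2$.}
Let $\varphi\in\mathcal C_c^\infty(D(0,1))$ be equal to $1$ near $0$. For $0<\varepsilon<1$, put $\varphi_\varepsilon:=\varphi(\cdot/\varepsilon)$ and
\[
\alpha_\varepsilon:=\varphi_\varepsilon(\xi_1-\xi_2),\qquad\beta_\varepsilon:=\varphi_\varepsilon(\xi_1-\xi_4).
\]
Let $A=a_1\otimes\overline{a_2}\otimes a_3\otimes\overline{a_4}$, and write $\alpha_\varepsilon=\int\check\varphi_\varepsilon(y)e^{iy\cdot(\xi_1-\xi_2)}\dd y$. By \eqref{e:holonomy},
\[
\Op(e^{iy\cdot\xi}a_j)u=\tau_{hy}u_j+\cO_{L^4}(h^2|y|).
\]
Moreover, $(\tau_{hy}u_1)\overline{(\tau_{hy}u_2)}$ is the ordinary translate by $hy$ of the function $u_1\overline{u_2}$. For fixed $\varepsilon$, it follows that
\[
\cM_h(\alpha_\varepsilon A)=\sum_{k\in\Gamma^*}\varphi_\varepsilon(hk)\,\langle e^{-ik\cdot x}u_1,u_2\rangle\,\langle e^{ik\cdot x}u_3,u_4\rangle+o(1).
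\]
The term $k=0$ tends to $\int_{Z_1}A$, by Lemma~\ref{l:que}. By Theorem~\ref{t:main}(i), the other terms contribute at most
\[
C\sum_{0<|k|\le\varepsilon\lambda}\frac1{\lambda|k|}\le C\varepsilon,
\]
where $C$ is bounded by a product of seminorms of the $a_j$. Summing over tensor products, and exchanging the indices $2$ and $4$, we get for every $A\in\mathcal C_c^\infty(\R^8)$
\begin{equation}\label{e:channels}
\cM(\alpha_\varepsilon A)=\int_{Z_1}A+\cO_A(\varepsilon),\qquad\cM(\beta_\varepsilon A)=\int_{Z_2}A+\cO_A(\varepsilon).
\end{equation}

\medskip\noindent\textbf{3. Conclusion.}
The function $(1-\alpha_\varepsilon)(1-\beta_{\varepsilon'})$ vanishes near $Z_1\cup Z_2$. Hence \eqref{e:support} gives
\[
\cM(A)=\cM(\alpha_\varepsilon A)+\cM\big(\beta_{\varepsilon'}(1-\alpha_\varepsilon)A\big).
\]
We first let $\varepsilon'\to0$. By \eqref{e:channels},
\[
\cM(A)=\int_{Z_1}A+\int_{Z_2}(1-\alpha_\varepsilon)A+\cO_A(\varepsilon).
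\]
Letting $\varepsilon\to0$ proves \eqref{e:M}, and therefore \eqref{e:goal}.

Finally, by \eqref{e:Ntau}, Lemma~\ref{l:multipliers} and \eqref{e:smallL4}, the remainder in \eqref{e:tau-op} is $\cO(h^{1/2})$ in $L^4$. Thus \eqref{e:wick} is the case $a_j=e^{iy_j\cdot\xi}\chi$ of \eqref{e:goal}. \qed

\begin{thebibliography}{99}

\bibitem{BLR} C.~Bardos, G.~Lebeau and J.~Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992).

\bibitem{Berry} M.~V.~Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).

\bibitem{Bou} J.~Bourgain, \emph{On toral eigenfunctions and the random wave model}, Israel J. Math. 201 (2014).

\bibitem{BK} J.~Buttcane and R.~Khan, \emph{On the fourth moment of Hecke--Maass forms and the random wave conjecture}, Compos. Math. 153 (2017).

\bibitem{Cooke} R.~Cooke, \emph{A Cantor--Lebesgue theorem in two dimensions}, Proc. Amer. Math. Soc. 30 (1971).

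\bibitem{Fur} H.~Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961).

\bibitem{GHK} O.~Glass and D.~Han-Kwan, \emph{On the controllability of the Vlasov--Poisson system in the presence of external force fields}, J. Differential Equations 252 (2012).

\bibitem{GW} A.~Granville and I.~Wigman, \emph{Planck-scale mass equidistribution of toral Laplace eigenfunctions}, Comm. Math. Phys. 355 (2017).

\bibitem{Han} X.~Han, \emph{Small scale quantum ergodicity in negatively curved manifolds}, Nonlinearity 28 (2015).

\bibitem{HejR} D.~A.~Hejhal and B.~N.~Rackner, \emph{On the topography of Maass waveforms for $\mathrm{PSL}(2,\mathbb Z)$}, Experiment. Math. 1 (1992).

\bibitem{HezR} H.~Hezari and G.~Rivi\`ere, \emph{$L^p$ norms, nodal sets, and quantum ergodicity}, Adv. Math. 290 (2016).

\bibitem{Hum} P.~Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. 371 (2018).

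\bibitem{HK} P.~Humphries and R.~Khan, \emph{On the random wave conjecture for dihedral Maa\ss{} forms}, Geom. Funct. Anal. 30 (2020).

\bibitem{Kato} T.~Kato, \emph{Smooth operators and commutators}, Studia Math. 31 (1968).

\bibitem{Le} J.~Lechaux, \emph{Long-time dynamics for the magnetic Schr\"odinger equation on the torus}, arXiv:2609.19224.

\bibitem{LR} S.~Lester and Z.~Rudnick, \emph{Small scale equidistribution of eigenfunctions on the torus}, Comm. Math. Phys. 350 (2017).

\bibitem{MR} L.~Morin and G.~Rivi\`ere, \emph{Quantum unique ergodicity for magnetic Laplacians on $\mathbb T^2$}, arXiv preprint (2024).

\bibitem{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem{Sogge88} C.~D.~Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988).

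\bibitem{Sogge16} C.~D.~Sogge, \emph{Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016).

\bibitem{Tartar} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV, Pitman, 1979.

\bibitem{Young} M.~P.~Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016).

\bibitem{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\bibitem{Zyg} A.~Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
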